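\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Asm}{\mathcal{A}}
\newcommand{\Sys}{\mathcal{S}}
\newcommand{\elt}{\mathsf{elt}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\piv}{\mathrm{piv}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\dia}[1]{\langle #1\rangle}

\title{Finite Open-World Query Answering\\ with Number Restrictions and Fixpoints}
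\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finite open-world query answering (FQA) asks whether a query holds in all finite instances that contain some given facts and satisfy some given constraints. It has been solved for constraints with number restrictions, by counting arguments, and for constraints with fixpoints, by automata. We solve it for constraints that have both. They are formulas of the two-way graded $\mu$-calculus, read on relations of any arity, together with functional dependencies whose one-attribute determinants are keys. For monadic Datalog queries, FQA is then 2EXPTIME-complete, and coNP-complete in data complexity. We also obtain that finite satisfiability for the two-way graded $\mu$-calculus, or the description logic $\mu\mathcal{ALCQI}$, is EXPTIME-complete. To our knowledge it was not known to be decidable. The proof rests on a new algorithm for infinite linear programs whose unknowns are indexed by tuples from a linear order.
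\end{abstract}

\section{Introduction}

A database rarely lists everything that is true, and integrity constraints describe what the missing facts may look like. A query is \emph{certain} if it holds in every completion of the data that obeys the constraints. As databases are finite, it is natural to consider finite completions only. Deciding certainty in this sense is the problem of \emph{finite open-world query answering} (FQA). Two features of constraint languages make it differ from its unrestricted version, and each has its own theory.

The first feature is \emph{number restrictions}. In a finite instance they combine with referential constraints to give pigeonhole arguments. For unary inclusion dependencies (UIDs) and functional dependencies (FDs), these arguments are captured by the cycle rule of Cosmadakis, Kanellakis and Vardi~\cite{CKV}. For richer logics of arity two, they are captured by linear inequalities~\cite{Cal,LST,PH}. Amarilli and Benedikt~\cite{AB} solved FQA for UIDs and FDs in arbitrary arity, and asked for similar results on more expressive constraints.

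The second feature is \emph{fixpoints}. They are needed to say that a hierarchy has no cycle, or that every chain of references leads to a root. With inverse roles they too can force infinite models. Boja\'nczyk~\cite{Boj} showed that finite satisfiability is decidable for the two-way $\mu$-calculus, and this was later extended to guarded fixpoint logics~\cite{BB,BCS}. None of these logics can express a key.

Over unrestricted models, the two features have long been known to be compatible: the $\mu$-calculus with inverse roles and counting is EXPTIME-complete~\cite{CDL,BLMV}, and it becomes undecidable if nominals are added~\cite{BP}. Over finite models, decidability is known for particular forms of recursion, such as transitive roles~\cite{GIM}, restricted regular expressions~\cite{JLZ}, or distinguished trees~\cite{CW}. \emph{We know of no earlier result that handles counting, inverse roles and arbitrary fixpoints over finite models, even in arity two and without a query.} The two methods do not combine directly. Linear inequalities forget which paths exist, while the automata-based constructions merge elements and so change the counts.

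\emph{This paper shows that the combination is decidable, in any arity, and with the same complexity as for unrestricted reasoning in arity two.} Our \emph{$\mu$-constraints} are formulas of the graded $\mu$-calculus that navigate between elements and the facts containing them. They include UIDs, disjunction, bounds on the number of facts in which an element occurs, acyclicity and reachability. We add FDs that are \emph{admissible}, meaning that every determinant made of one attribute is a key. This covers all schemas in Boyce--Codd normal form, and puts no condition on larger determinants.

\begin{theorem}\label{thm:intro}
FQA for monadic Datalog queries under $\mu$-constraints and admissible FDs is 2EXPTIME-complete in combined complexity, and coNP-complete in data complexity.
\end{theorem}

The case without a query settles the underlying question in modal logic:

\begin{corollary}\label{cor:mu}
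Finite satisfiability for the two-way graded $\mu$-calculus is EXPTIME-complete, with numbers written in binary.
\end{corollary}

Theorem~\ref{thm:intro} does not subsume the result of~\cite{AB}, where the constraints are much weaker but the FDs are arbitrary. With our constraints, arbitrary FDs make the problem undecidable (Proposition~\ref{prp:undec}).

The idea is to certify fixpoints by numerical ranks, and to count elements \emph{separately for each tuple of ranks}. As we have no bound on the ranks, this gives an infinite linear program. However, the program only refers to the order between ranks, so it has a finite description. Our main technical result (Theorem~\ref{thm:lp}) is an algorithm for such programs. They were previously solved when each equation is indexed by a single ordered value~\cite{HL}, and for tuples of values that can only be tested for equality~\cite{GHL}. We need tuples and order together.

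Several ingredients come from earlier work:
\begin{itemize}
\item ranks as certificates for least fixpoints~\cite{SE,EJ}, which are also the starting point of~\cite{Boj};
\item covers of large girth, to remove unwanted query matches~\cite{Otto,PH,AB};
\item the repeated deletion of rules that cannot occur in a cycle, as in~\cite{KS} and in termination analysis~\cite{BA}, with a test from each end of the order as in~\cite{FH,HL};
\item Pestov's fixed point theorem~\cite{Pes} as a way to make a witness symmetric, as in~\cite{BPT}.
\end{itemize}
What is new is a recursion that fixes one value of the order at a time, and the proof that it is complete. That proof does not build a solution. It shows that when there is none, the space of constraints carries an invariant ordering, and that the algorithm detects the top layer of any such ordering.

\paragraph{Paper structure}
Section~\ref{sec:back} gives the definitions. Section~\ref{sec:main} states the main result, proves the lower bounds and outlines the rest. Sections~\ref{sec:lp} and~\ref{sec:complete} solve the linear programs, and can be read on their own. Section~\ref{sec:ranks} replaces fixpoints by ranks, Section~\ref{sec:cycles} deals with queries and FDs, and Section~\ref{sec:together} completes the reduction.

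\section{Background}\label{sec:back}

\subsection{Instances and Constraints}

\paragraph{Instances}
A \emph{schema} is a finite set of relation names $R$, each with an arity $|R|\ge1$ and with \emph{positions} $R^1,\dots,R^{|R|}$. An \emph{instance} $I$ is a set of facts $R(a_1,\dots,a_{|R|})$, and $\dom(I)$ is the set of elements occurring in them. Instances are finite unless we say otherwise. The \emph{incidence graph} $G(I)$ is an undirected multigraph whose nodes are the elements and the facts of $I$. For each fact $F=R(\mathbf a)$ and position $R^p$, it has an edge labeled $R^p$ between $F$ and $a_p$. We call $I$ \emph{connected} if $G(I)$ is.

\paragraph{Functional dependencies}
An \emph{FD} $R^L\to R^p$, where $L\ne\emptyset$ and $p\notin L$, says that two $R$-facts that agree on the positions of $L$ agree on position $p$. We call $L$ its \emph{determinant}. A position $R^p$ is a \emph{key} if no element occurs at $R^p$ in two different facts. A set of FDs is \emph{admissible} if, whenever it has an FD with determinant $\{R^p\}$, it implies that $R^p$ is a key.

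\paragraph{Fixpoint constraints}
Formulas are evaluated at the nodes of $G(I)$. They are given by
\[
\varphi ::= \top \mid \bot \mid \elt \mid \neg\elt \mid X \mid \varphi\wedge\varphi \mid \varphi\vee\varphi \mid \dia{\rho}_n\varphi \mid [\rho]_n\varphi \mid \mu X.\varphi \mid \nu X.\varphi,
\]
where $\rho$ is a position and $n\geq1$ is written in binary; we omit $n$ when it is $1$. The atom $\elt$ holds at elements. The formula $\dia{\rho}_n\varphi$ holds at a node if at least $n$ of its $\rho$-edges lead to nodes satisfying $\varphi$. Its dual $[\rho]_n\varphi$ holds if fewer than $n$ of them lead to nodes violating $\varphi$. The operators $\mu$ and $\nu$ denote least and greatest fixpoints over sets of nodes. Closed formulas can be negated by duality.

A \emph{$\mu$-constraint} is a closed formula, and $I$ \emph{satisfies} it if it holds at all elements of $I$. For instance, the UID $R^p\subseteq S^q$ is $[R^p]\bot\vee\dia{S^q}\top$. The position $R^p$ is a key iff $[R^p]_2\bot$ is satisfied. A binary relation $E$ has no infinite path iff $\mu X.[E^1][E^2]X$ is satisfied.

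\begin{example}
Take binary relations $F,G,H$, the UIDs $F^1\subseteq G^2$, $G^1\subseteq F^2$, $F^2\subseteq H^1$, $H^2\subseteq G^2$, and the keys $F^1$ and $G^1$. Also require that $F\cup H$ has no infinite path. There is an infinite model, with the facts $G(b_0,c)$ and $F(a_i,b_i)$, $G(b_{i+1},a_i)$, $H(b_i,c)$ for $i\ge0$. If we drop the keys, then $\{F(a,b),G(b,a),G(b,c),H(b,c)\}$ is a finite model. If we drop the fixpoint, then $\{F(a,b),G(b,a),H(b,a)\}$ is one.

With all the constraints, no finite model has an $F$-fact. Indeed, the numbers of elements at the positions satisfy $|F^2|\le|F^1|\le|G^2|\le|G^1|\le|F^2|$. Hence $G^2\subseteq F^1$, and any $F$-fact starts an infinite path alternating between $F$ and $H$.
\end{example}

\subsection{Queries and QA}

Queries are Boolean and have no constants. A \emph{conjunctive query} (CQ) is a non-empty instance $q$, and it \emph{holds} in $I$ if it has a homomorphism to $I$. A \emph{monadic Datalog query} is a finite set of rules $B\to P(x)$ and $B\to\mathsf{goal}$. Here, $B$ is a non-empty conjunction of atoms over the schema and over auxiliary unary predicates, $P$ is an auxiliary predicate, and $x$ occurs in $B$. The query holds in $I$ if the rules derive $\mathsf{goal}$. Unions of CQs are a special case.

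The input of \emph{FQA} is an instance $I_0$, a $\mu$-constraint, a set of FDs and a query. The question is whether the query holds in every finite $I\supseteq I_0$ that satisfies the constraint and the FDs. \emph{Finite consistency} asks whether there is such an $I$ at all. In \emph{data complexity}, everything but $I_0$ is fixed.

\section{Main Result and Overall Approach}\label{sec:main}

We prove the following, which contains Theorem~\ref{thm:intro}.

\begin{theorem}[Main theorem]\label{thm:main}
Under $\mu$-constraints and admissible FDs, finite consistency is EXPTIME-complete. FQA for monadic Datalog queries is 2EXPTIME-complete, and coNP-complete in data complexity.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:mu}]
See a Kripke structure as an instance with unary and binary relations. Translate a proposition $P$ to $\dia{P^1}\top$ and its negation to $[P^1]\bot$. Translate the graded modalities of a role $r$ to $\dia{r^1}_n\dia{r^2}$ and $[r^1]_n[r^2]$, and exchange $r^1$ and $r^2$ for the inverse role. Let $\psi'$ be the translation of a formula $\psi$, and let $S$ be a fresh unary relation. Then $\psi$ holds at some point of a finite structure iff $\{S(a)\}$ is finitely consistent with $[S^1]\bot\vee\psi'$. This gives the upper bound. The lower bound holds for the plain modal $\mu$-calculus, which is EXPTIME-hard~\cite{FL} and has the finite model property~\cite{Koz}.
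\end{proof}

The same translation shows that finite consistency is EXPTIME-hard. For FQA, entailment of CQs is 2EXPTIME-hard in the description logic $\mathcal{ALCI}$~\cite{Lutz}, whose axioms are $\mu$-constraints, and for this logic finite and unrestricted entailment agree~\cite{BGO}. For data complexity, a fixed constraint can say that every element has one of three colors and that adjacent elements share no color. An instance that encodes a graph then entails the false query iff the graph is not 3-colorable. So only the upper bounds remain to be shown.

\subsection{The Restriction on FDs}

Admissibility cannot be dropped, even in the absence of fixpoints.

\begin{proposition}\label{prp:undec}
Finite consistency is undecidable for $\mu$-constraints without fixpoints together with FDs whose determinants have size one.
\end{proposition}

\begin{proof}
It is undecidable whether a finite set of tiles has a doubly periodic tiling of the plane~\cite{GK}. Take a relation $R$ with positions $D$, $A_i$, $B_j$, $C_{ij}$ for $i,j\in\{0,1\}$, and the FDs $A_i\to C_{ij}$ and $B_j\to C_{ij}$. Let $I_0$ be one $R$-fact with distinct elements. Using unary relations on the element at position $D$, give each $R$-fact exactly one color $(x,y,\tau)$, where $\tau$ is a tile and $(x,y)\in\{0,1\}^2$ is the \emph{parity}. We require the following.
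\begin{itemize}
\item Each fact $F$ of color $(x,y,\tau)$ agrees on $A_x$ with a fact $h(F)$ of color $(1-x,y,\tau')$, where $\tau'$ may be placed to the right of $\tau$.
\item It agrees on $B_y$ with a fact $v(F)$ of color $(x,1-y,\tau'')$, where $\tau''$ may be placed above $\tau$.
\item At each position $C_{ij}$, each element occurs in at most one fact of each parity.
\end{itemize}
These are $\mu$-constraints without fixpoints. In a finite model, the FDs imply that $h(v(F))$ and $v(h(F))$ both agree with $F$ on $C_{xy}$. They have the same parity, so they are equal. Thus $h$ and $v$ are commuting maps on a finite set. For $N\geq1$ such that $h^N$ and $v^N$ are idempotent, the fact $h^N(v^N(F))$ is fixed by both $h^N$ and $v^N$, and yields a periodic tiling.

Conversely, take a tiling of a torus with even sides, and create one fact per cell. At $D$, put the cell. At $A_i$, put the horizontal pair of cells that contains it and starts in a column of parity $i$. At $B_j$, put the analogous vertical pair. At $C_{ij}$, put the $2\times2$ block that contains it and whose lower left corner has parity $(i,j)$. Use different elements for different positions. All constraints then hold.
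\end{proof}

\subsection{Proof Structure}\label{sec:simplify}

We first simplify the input in three ways.

\paragraph{FDs}
We may assume that $I_0$ satisfies the FDs, as otherwise it has no completion. For each determinant $\{R^p\}$, we add the conjunct $[R^p]_2\bot$ to the constraint and remove the FDs with this determinant. By admissibility, this does not change the models. We also add $[R^1]_2\bot$ for every unary relation $R$, including those introduced below; all instances satisfy it. The remaining FDs have determinants of size at least two.

\paragraph{Datalog rules}
For each auxiliary predicate $P$, add unary relations $P$ and $\bar P$ to the schema, and require every element to be in one of them. Forbid the CQ $B\wedge\bar P(x)$ for each rule $B\to P(x)$, and the CQ $B$ for each rule $B\to\mathsf{goal}$. An instance has an expansion that meets these conditions iff it has sets that are closed under the rules and do not trigger $\mathsf{goal}$, that is, iff the query fails.

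\paragraph{Disconnected CQs}
A CQ fails iff one of its connected components fails. We try all ways of choosing one component in each forbidden CQ. There are at most exponentially many, and their number does not depend on $I_0$.

\medskip
We are left with an instance $I_0$, a $\mu$-constraint $\varphi$, a set $\Phi$ of FDs that hold in $I_0$ and have determinants of size at least two, and a set $\FF$ of connected CQs. A \emph{countermodel} is a finite $I\supseteq I_0$ that satisfies $\varphi$ and $\Phi$ and in which no CQ of $\FF$ holds. We must decide whether there is one. Finite consistency is the case $\FF=\emptyset$. Table~\ref{tab:road} lists the steps.

\begin{table}[h]
\centering
\caption{Steps of the proof.}\label{tab:road}
\begin{tabular}{lll}
\toprule
 & \textbf{Object} & \textbf{Outcome}\\
\midrule
Sections \ref{sec:lp}--\ref{sec:complete} & ordered linear systems & solved\\
Section \ref{sec:ranks} & fixpoints & replaced by local comparisons of ranks\\
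Section \ref{sec:cycles} & CQs and FDs & replaced by local conditions\\
Section \ref{sec:together} & local conditions & encoded as an ordered system\\
\bottomrule
\end{tabular}
\end{table}

\section{Solving Ordered Linear Systems}\label{sec:lp}

This section and the next prove the following, in the terms defined just below.

\begin{theorem}[Ordered systems]\label{thm:lp}
Given an ordered system of size $L$ and dimension $k$, we can compute its live rules in time $L^{O((k+1)^2)}$.
\end{theorem}

\subsection{Ordered Systems}

Our application needs one linear order, but the recursion will cut it into several. So let the set of \emph{atoms} be $\{1,\dots,m\}\times\QQ$, ordered lexicographically, and call the first component of an atom its \emph{sort}. Let $\GG_s$ be the group of order automorphisms that move only atoms of sort $s$, and let $\GG=\GG_1\times\dots\times\GG_m$. The \emph{shape} of a finite set of atoms is the list of the sorts of its members, in increasing order. Two finite sets have the same shape iff some $\pi\in\GG$ maps one to the other.

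\begin{definition}
An \textbf{ordered system} consists of a number $m\geq1$ of sorts, a finite set of \textbf{places}, each with a shape, and a finite family of rules. A \textbf{token} is a pair of a place and a set of atoms having the shape of that place. The \textbf{dimension} is the largest number of atoms in a token. Let $V$ be the vector space over $\QQ$ whose basis is the set of tokens; the group $\GG$ acts on it linearly. A \textbf{rule} $r$ consists of a finite set $A_r$ of atoms, its \textbf{registers}, and a vector $v_r\in V$ whose tokens only use atoms of $A_r$.

A \textbf{firing} of $r$ is its image under some $\pi\in\GG$. It has the registers $\pi A_r$ and the \textbf{effect} $\pi v_r$. A \textbf{balance} is a finite family of firings, with positive rational weights, such that the weighted sum of the effects is zero. A rule is \textbf{live} if one of its firings occurs in a balance, and \textbf{dead} otherwise.
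\end{definition}

A balance is thus a nonnegative solution with finite support to a homogeneous system that has one unknown per firing and one equation per token.

\begin{example}\label{exa:cross}
Take one sort and one place, whose tokens are pairs $[a,b]$ with $a<b$. Take one rule, with registers $a<b<c<d$ and vector $[a,c]+[b,d]-[a,d]-[b,c]$. It preserves the number of tokens, and even the multisets of left and right endpoints. Still, it is dead, because each firing decreases the sum of the squared lengths.
\end{example}

\subsection{The Tests}

We use two kinds of tests. The first ignores the atoms. For $v\in V$, let $\bar v$ be the vector, indexed by places, that sums the coefficients of $v$ on the tokens of each place.

\begin{definition}
A rule $r$ \textbf{passes the counting test} if there are rationals $x_{r'}\ge0$, one for each rule $r'$, such that $x_r>0$ and $\sum_{r'}x_{r'}\bar v_{r'}=0$.
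\end{definition}

The second kind looks at one atom at a time. Let the dimension be $k\geq1$, and fix a sort $s$ and an atom $c$ of that sort. For $v\in V$, let $\partial_c v$ be the part of $v$ on the tokens that contain $c$. Removing $c$ splits $s$ into two sorts, each isomorphic to $\QQ$. The group for the resulting $m+1$ sorts is the stabilizer of $c$ in $\GG$. We see a token of a place $p$ whose $i$-th atom is $c$ as a token of a new place $(p,i)$, with $c$ removed. These new tokens have at most $k-1$ atoms.

Let $r$ be a rule and $a$ a register of $r$ of sort $s$. Choose $\pi\in\GG$ with $\pi a=c$. The \emph{derived rule} $r_a$ has the registers $\pi A_r\setminus\{c\}$ and the vector $\partial_c\pi v_r$. Its firings correspond exactly to the firings of $r$ that send $a$ to $c$, with $\partial_c$ applied to the effect.

\begin{definition}
The \textbf{downward scan} of sort $s$ works on the pairs $(r,a)$ where $a$ is a register of $r$ of sort $s$. Initially no pair is \textbf{cleared}. A pair $(r,a)$ is \textbf{exposed} if $(r,a')$ is cleared for all registers $a'>a$ of $r$ of sort $s$. In each round, we form the ordered system of the derived rules of all exposed pairs, and we clear the pairs whose derived rule is live in it. We stop when a round clears nothing new. A rule \textbf{passes} the scan if all its pairs are cleared.

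The \textbf{upward scan} is the same with $a'<a$ in place of $a'>a$.
\end{definition}

In Example~\ref{exa:cross}, the downward scan first exposes $d$. The derived rule replaces a token $[a]$ by a token $[b]$ with $a<b$, so it is dead. Hence $d$ is never cleared and the rule fails.

\begin{lemma}[Soundness]\label{lem:sound}
A live rule passes the counting test and all scans.
\end{lemma}

\begin{proof}
For the counting test, apply $v\mapsto\bar v$ to a balance. For the scans, by symmetry, consider the downward scan of a sort $s$, and assume that some balance contains a firing of a rule that fails it. In each such firing, mark the image of the largest uncleared register of sort $s$. Applying an element of $\GG$ to the whole balance, we may assume that the largest marked atom is $c$.

Consider a firing of the balance that sends a register $a$ of its rule $r$ to $c$. Then $(r,a)$ is exposed, since an uncleared register above $a$ would give a marked atom above $c$. All other firings have effects on which $\partial_c$ vanishes. So applying $\partial_c$ gives a balance of derived rules of exposed pairs. It involves an uncleared pair, namely one that caused $c$ to be marked. This contradicts the fact that the scan has stopped.
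\end{proof}

The converse does not hold rule by rule, but it holds for the system as a whole. We prove this in Section~\ref{sec:complete}.

\begin{proposition}[Completeness]\label{prp:complete}
If an ordered system has a dead rule, then some rule fails the counting test, or the dimension is positive and some rule fails a scan.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Run the counting test, by linear programming. If $k\ge1$, also run both scans of every sort, by recursive calls in dimension at most $k-1$. Delete the rules that fail, and repeat until no rule fails. By Lemma~\ref{lem:sound}, we only delete dead rules, which does not change the balances. By Proposition~\ref{prp:complete}, the remaining rules are all live.

For the running time, note that $k\le L$ and that a rule has at most $L$ registers. At recursion depth $j\le k$, there are at most $L^{j+1}$ rules and $L+j$ sorts. So a call performs $L^{O(k+1)}$ deletion steps, each with $O(L)$ scans of $L^{O(k+1)}$ rounds, and its other work takes time $L^{O(k+1)}$. As the depth is at most $k$, the bound follows.
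\end{proof}

\section{Completeness of the Tests}\label{sec:complete}

We prove Proposition~\ref{prp:complete}. Fix an ordered system with a dead rule. Let $E$ be the set of effects of firings, and let $W\subseteq V$ be its span. We order $V$ in a $\GG$-invariant way, and compare the magnitudes of the effects. If there is a largest magnitude, a rule fails the counting test. If there is none, a rule fails a scan.

\subsection{An Invariant Order}

We use the following form of Ramsey's theorem. The topology on automorphisms is that of pointwise convergence, with $\QQ$ discrete.

\begin{theorem}[Pestov~\cite{Pes}]\label{thm:pestov}
Every continuous action of $\mathrm{Aut}(\QQ,<)$ on a non-empty compact Hausdorff space has a fixed point.
\end{theorem}

The same holds for $\GG$: the fixed points of one factor form a compact set on which the other factors act. We will apply this to closed invariant subsets of product spaces $K^V$ and $K^{\text{tokens}}$ with $K$ compact. The action on them is continuous, because each coordinate mentions finitely many atoms.

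\begin{lemma}[Invariant order]
There is a $\GG$-invariant set $P\subseteq V$ such that:
\begin{enumerate}
\item $P$ is closed under sums and nonnegative rational multiples, and $P\cup-P=V$;
\item $E\subseteq P$;
\item $-v\notin P$ whenever $v$ is the effect of a firing of a dead rule.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets that satisfy (1)--(3) form a closed invariant subset of $\{0,1\}^V$. By Theorem~\ref{thm:pestov}, it suffices to show that this subset is non-empty. By compactness, it suffices to satisfy (1) together with (2) and (3) for a finite set of firings.

If $v$ is the effect of one of these firings and its rule is dead, then $-v$ is not a nonnegative combination of their effects. By Farkas' lemma, some linear form is nonnegative on all their effects and positive on $v$. Let $f$ be the sum of these forms over all such $v$, and take $P=\{u\mid f(u)\ge0\}$.
\end{proof}

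Write $u\le v$ if $v-u\in P$. This is an invariant total preorder. All effects are $\geq0$ and at least one is $>0$. Let $|v|$ be $v$ if $v\ge0$, and $-v$ otherwise. Write $u\preceq v$ if $|u|\le n|v|$ for some integer $n\geq1$. This is again an invariant total preorder; we write $\prec$ for its strict part and $\asymp$ for its equivalence. We use two immediate properties:
\begin{itemize}
\item a linear combination of vectors is $\preceq$ the $\preceq$-largest of these vectors;
\item a combination of effects with positive coefficients is $\asymp$ the $\preceq$-largest of these effects.
\end{itemize}
We compare firings by comparing their effects.

\subsection{When There Is a Largest Effect}

This case always occurs in dimension $0$, where $E$ is finite.

\begin{lemma}\label{lem:max}
If a firing of a rule $r$ is $\preceq$-largest in $E$, then $r$ fails the counting test.
\end{lemma}

\begin{proof}
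By invariance, the effect $g$ of any firing of $r$ is $\preceq$-largest, and in particular $g>0$. Every $w\in W$ lies between $-ng$ and $ng$ for some $n$, so we can define the real number
\[
f_g(w)=\sup\{x\in\QQ\mid xg\le w\}.
\]
The map $f_g$ is $\QQ$-linear and nonnegative on $E$, and $f_g(g)=1$. For two firings of $r$, with effects $g$ and $g'$, we have $f_{g'}=f_g/f_g(g')$ with $f_g(g')>0$. Let $f=f_{v_r}$.

We first show that $f$ is invariant. Let $w\in W$ and $\pi\in\GG$. Choose a firing of $r$, with effect $g$, whose registers lie above all atoms of $w$ and $\pi w$ in each sort. Some $\pi'\in\GG$ fixes these registers and agrees with $\pi$ on the atoms of $w$. Then $f_g(\pi w)=f_{\pi'g}(\pi'w)=f_g(w)$. As $f$ is proportional to $f_g$, we get $f(\pi w)=f(w)$.

Now assume that $r$ passes the counting test with the numbers $x_{r'}$, and let $w=\sum_{r'}x_{r'}v_{r'}$. We have $\bar w=0$ and $f(w)\ge x_r>0$. After scaling, $w$ has integer coefficients. Any map $\theta$ from tokens to the circle $\RR/\ZZ$ extends additively to integer vectors. Let $\Theta$ be the set of those $\theta$ such that $\theta(\pi w)=1/2$ for all $\pi\in\GG$. It is compact and invariant. It is non-empty: extend $f$ to a $\QQ$-linear map from $V$ to $\RR$, and take $f/(2f(w))$ modulo $1$.

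By Theorem~\ref{thm:pestov}, some $\theta\in\Theta$ is invariant, and hence constant on the tokens of each place. As $\bar w=0$, this gives $\theta(w)=0$, contradicting $\theta(w)=1/2$.
\end{proof}

\subsection{When There Is No Largest Effect}

Assume now that $E$ has no $\preceq$-largest element. We first find a sort and a direction that govern the magnitudes. Call a set of firings \emph{cofinal} if every firing is $\preceq$ one of its members. For firings $g$ and $g'$, write $g\lhd_s g'$ if all registers of sort $s$ of $g$ are below all those of $g'$.

\begin{lemma}[Dominant sort]\label{lem:sort}
There are a rule $r$ and a sort $s$ such that the firings of $r$ are cofinal, $r$ has a register of sort $s$, and one of the following holds:
\begin{itemize}
\item for all firings $g\lhd_s g'$ of $r$, we have $g\prec g'$;
\item for all firings $g\lhd_s g'$ of $r$, we have $g'\prec g$.
\end{itemize}
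\end{lemma}

\begin{proof}
Downward closed sets for a total preorder are nested, and there are finitely many rules. So the firings of some rule $r$ are cofinal. Fix a firing $g_0$ of $r$. For each sort $t$, let $D_t$ be the set of firings that are $\preceq\tau g_0$ for some $\tau\in\GG_t$. Choose $s$ such that $D_s$ contains all the $D_t$.

The set $D_s$ is invariant under $\GG_s$. It is also invariant under any $\tau\in\GG_t$ with $t\ne s$. Indeed, $\tau g_0\preceq\sigma_0g_0$ for some $\sigma_0\in\GG_s$, so for every $\sigma\in\GG_s$ we have
\[
\tau\sigma g_0=\sigma\tau g_0\preceq\sigma\sigma_0g_0 .
\]
Thus $D_s$ contains all firings of $r$, which means that $\GG_sg_0$ is cofinal. By invariance, $\GG_sg$ is cofinal for every firing $g$ of $r$. As there is no largest effect, $r$ has a register of sort $s$.

The pairs $g\lhd_s g'$ where $g$ and $g'$ are firings of $r$ with the same registers outside sort $s$ form one orbit of $\GG$. So they all satisfy $g\prec g'$, or all satisfy $g'\prec g$, or all satisfy $g\asymp g'$. The last case is impossible. Any two members of $\GG_sg_0$ have a common $\lhd_s$-successor in $\GG_sg_0$, so they would all be equivalent, and $g_0$ would be largest. The first two cases are exchanged by reversing the order on sort $s$, so assume the first.

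It remains to treat firings $g\lhd_s g'$ of $r$ that may differ on other sorts. By cofinality, $g\preceq\sigma g'$ for some $\sigma\in\GG_s$. Choose $\sigma'\in\GG_s$ such that $\sigma g'\lhd_s\sigma'g'$ and $g\lhd_s\sigma'g'$. By the previous paragraph, $g\preceq\sigma g'\prec\sigma'g'$. Some element of $\GG_s$ fixes $g$ and maps $\sigma'g'$ to $g'$, so $g\prec g'$.
\end{proof}

Fix such $r$ and $s$. We treat the first case of the lemma and show that $r$ fails the downward scan of $s$. The second case is symmetric, with the upward scan. We identify the atoms of sort $s$ with $\QQ$, and let $\GG$ act on $\RR\cup\{-\infty\}$ by extending its action on them. The \emph{pivot} of a vector $w\in W$ is
\[
\piv(w)=\inf\{c\in\QQ\mid w\preceq g\text{ for a firing $g$ of $r$ whose registers of sort $s$ are all }<c\}.
\]
By cofinality, $\piv(w)<+\infty$.

\begin{lemma}[Pivots]\label{lem:piv}
The following hold.
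\begin{enumerate}
\item For $w\in W$ and $\pi\in\GG$, we have $\piv(\pi w)=\pi\,\piv(w)$.
\item The pivot of $w\in W$ is $-\infty$ or an atom of sort $s$ that occurs in $w$.
\item The pivot of a combination of effects with positive coefficients is the largest pivot of these effects.
\item The pivot of $v_r$ is not $-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from the invariance of $\preceq$. For (2), any other real number is moved by some element of $\GG_s$ that fixes all atoms of $w$, which would contradict (1). Item (3) holds because $w\preceq w'$ implies $\piv(w)\le\piv(w')$. For (4), let $a$ be the least register of $r$ of sort $s$. By Lemma~\ref{lem:sort}, every firing of $r$ whose registers of sort $s$ are all below $a$ is $\prec v_r$. Hence $\piv(v_r)\ge a$.
\end{proof}

\begin{lemma}\label{lem:nomax}
If the downward scan of $s$ clears a pair $(r',a)$, then $\piv(v_{r'})<a$.
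\end{lemma}

\begin{proof}
We use induction on the rounds. Let $(r',a)$ be exposed at the start of a round. By the induction hypothesis, $\piv(v_{r'})$ is not a register above $a$. So $\piv(v_{r'})\le a$ by Lemma~\ref{lem:piv}(2).

Consider a balance of the derived system of this round. It corresponds to firings of the original rules, each sending the register of an exposed pair to $c$, whose weighted sum of effects $u$ satisfies $\partial_cu=0$. By the previous paragraph and Lemma~\ref{lem:piv}(1), each of these effects has pivot at most $c$. The atom $c$ does not occur in $u$, so $\piv(u)\ne c$ by Lemma~\ref{lem:piv}(2). By Lemma~\ref{lem:piv}(3), each of the effects then has pivot less than $c$. By Lemma~\ref{lem:piv}(1), every pair used in the balance satisfies the claim.
\end{proof}

By Lemma~\ref{lem:piv}(2) and (4), the pivot of $v_r$ is a register $a$ of $r$. By Lemma~\ref{lem:nomax}, the pair $(r,a)$ is never cleared, so $r$ fails the scan. Together with Lemma~\ref{lem:max}, this proves Proposition~\ref{prp:complete}, and hence Theorem~\ref{thm:lp}.

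\section{From Fixpoints to Ranks}\label{sec:ranks}

We return to the problem of Section~\ref{sec:simplify}. This section recalls how to certify $\varphi$ by local conditions~\cite{SE,EJ}, in the form that we need. It applies to any finite multigraph whose edges are labeled by positions and in which some nodes are marked as elements.

\begin{proposition}[Local certificates]\label{prp:cert}
The formula $\varphi$ holds at all elements of such a graph iff the graph has a labeling that is correct at every node and puts $\varphi$ in the type of every element.
\end{proposition}

To define labelings, we use the evaluation game. Assume that each variable of $\varphi$ is bound once. Number the variables $X_1,X_2,\dots$ so that a variable bound within the scope of another has a larger number. A configuration is a pair $(v,\psi)$ of a node and a subformula.
\begin{itemize}
\item At $\top$, $\bot$, $\elt$ or $\neg\elt$, Eve wins iff the formula is true at $v$.
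\item At a disjunction Eve chooses a disjunct, and at a conjunction Adam chooses a conjunct.
\item From $\mu X.\psi'$ or $\nu X.\psi'$, and from the variable $X$ bound there, the play moves to $(v,\psi')$.
\item At $\dia{\rho}_n\psi'$, Eve chooses $n$ distinct $\rho$-edges at $v$ and Adam chooses one of them. At $[\rho]_n\psi'$, Eve chooses fewer than $n$ such edges and Adam chooses a $\rho$-edge at $v$ that is not among them. In both cases the play moves to $(v',\psi')$, where $v'$ is the other end of Adam's edge.
\end{itemize}
A player who cannot move loses. Eve wins an infinite play iff, among the variables visited infinitely often, the one with the least number is bound by $\nu$. It is standard that $\varphi$ holds at $v$ iff Eve wins from $(v,\varphi)$, and that she has one positional strategy that wins from all her winning configurations~\cite{EJ,KSV}.

\begin{definition}
A \textbf{label} for a node $v$ consists of a \textbf{type} $t(v)$, which is a set of subformulas, and a \textbf{rank} $\rk_i(v,\psi)\in\QQ$ for each subformula $\psi$ and each variable $X_i$ bound by $\mu$. A \textbf{labeling} gives a label to every node.

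A move from $(v,\psi)$ to $(v',\psi')$ is \textbf{safe} if $\psi'\in t(v')$ and the following holds for every $X_i$ bound by $\mu$: unless $\psi\in\{X_1,\dots,X_{i-1}\}$, we have $\rk_i(v,\psi)\ge\rk_i(v',\psi')$, with strict inequality if $\psi=X_i$.

The labeling is \textbf{correct} at $v$ if every $\psi\in t(v)$ satisfies the following:
\begin{itemize}
\item if $\psi$ is $\top$, $\bot$, $\elt$ or $\neg\elt$, then it is true at $v$;
\item if $\psi$ is a disjunction, then some move from $(v,\psi)$ is safe;
\item if $\psi$ is a conjunction, a fixpoint or a variable, then all moves from $(v,\psi)$ are safe;
\item if $\psi=\dia{\rho}_n\psi'$, then at least $n$ of the $\rho$-edges at $v$ give safe moves;
\item if $\psi=[\rho]_n\psi'$, then fewer than $n$ of the $\rho$-edges at $v$ give unsafe moves.
\end{itemize}
\end{definition}

A label has at most $|\varphi|^2$ ranks, and correctness only depends on how ranks compare.

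\begin{proof}[Proof of Proposition~\ref{prp:cert}]
Given a correct labeling, Eve can ensure from any $(v,\psi)$ with $\psi\in t(v)$ that all moves are safe. She then wins all finite plays. Suppose that she loses an infinite one, and let $X_i$ be the least variable visited infinitely often. From some point on, $\rk_i$ never increases, and it decreases infinitely often. This is impossible, as the graph is finite.

Conversely, let $t(v)$ be the set of those $\psi$ such that Eve wins from $(v,\psi)$, and fix her positional strategy. For $\psi\in t(v)$, consider the finite partial plays from $(v,\psi)$ that follow the strategy and do not visit $X_1,\dots,X_{i-1}$. Let $\rk_i(v,\psi)$ be the largest number of visits to $X_i$ in such a play. Let it be $0$ if there is no such play or if $\psi\notin t(v)$. This number is finite, since a play that visits some $(v',X_i)$ twice contains a cycle on which Adam would win. Every move allowed by the strategy from a winning configuration is then safe, so the labeling is correct.
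\end{proof}

\section{Removing Short Cycles}\label{sec:cycles}

The FDs of $\Phi$ and the CQs of $\FF$ are not local conditions, because they can see cycles. We make them local by passing to a cover without short cycles, except for those within $I_0$. To keep the latter, we treat $I_0$ as one block. We will prove:

\begin{proposition}\label{prp:asm}
If there is a countermodel, then there is a valid assembly with exactly one base piece. If there is a valid assembly, then there is a countermodel.
\end{proposition}

\subsection{Assemblies}

\begin{definition}
An \textbf{assembly} $\Asm$ consists of finitely many elements and finitely many \textbf{pieces}. Each piece has an instance as its \textbf{template}. This is $I_0$ for a \textbf{base piece}, and $\{R(1,\dots,|R|)\}$ for a \textbf{fact piece} of relation $R$. The elements of the template are the \textbf{ports} of the piece, and each port is attached to an element of $\Asm$. We require that there is at least one base piece, and that each element has at most one port of a base piece attached to it.

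The graph $G(\Asm)$ is the disjoint union of the elements and of the incidence graphs of the templates of all pieces, with each port identified with its element. The \textbf{skeleton} of $\Asm$ is the bipartite multigraph on elements and pieces that has one edge for each port.
\end{definition}

Let $n_\FF$ be the largest number of facts in a CQ of $\FF$, or $0$ if $\FF$ is empty. A \emph{pattern} is a connected instance with between $1$ and $n_\FF$ facts and a distinguished element, its \emph{root}, taken up to isomorphism. The set $\PP$ of patterns has exponential size and does not depend on $I_0$. A pattern \emph{matches at} an element $a$ of an instance if some homomorphism sends its root to $a$.

Let $T$ be a template, and let $\lambda$ give a set of patterns to each of its ports. Build the instance $T^\lambda$ by attaching to each port $i$, by the root, a fresh copy of each pattern of $\lambda(i)$. We say that $\lambda$ is \emph{closed} on $T$ if every pattern that matches at a port $i$ in $T^\lambda$ belongs to $\lambda(i)$.

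\begin{definition}\label{def:valid}
An assembly is \textbf{valid} if there are a labeling of $G(\Asm)$ and a set $\lambda(a)\subseteq\PP$ for each element $a$ such that:
\begin{enumerate}
\item the labeling is correct at every node, and $\varphi\in t(a)$ for every element $a$;
\item for every piece, $\lambda$ is closed on its template, where each port gets the set of its element;
\item no CQ of $\FF$ holds in a pattern of any $\lambda(a)$.
\end{enumerate}
\end{definition}

The first claim of Proposition~\ref{prp:asm} is now easy. See a countermodel $I$ as an assembly with one base piece and with one fact piece for each fact of $I\setminus I_0$. Condition (1) follows from Proposition~\ref{prp:cert}. Let $\lambda(a)$ be the set of patterns that match at $a$ in $I$. For each piece, $T^\lambda$ has a homomorphism to $I$ that sends each port to its element, which gives (2). Condition (3) holds because no CQ of $\FF$ holds in $I$.

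\subsection{From Assemblies to Countermodels}

A \emph{cover} of a multigraph is a multigraph with a surjective homomorphism to it that is bijective on the edges at each node. Every finite multigraph has finite covers with no cycle shorter than any given bound, where two parallel edges count as a cycle. They are obtained as products with finite groups of large girth; see~\cite{Otto,AB}.

Take a valid assembly, and such a cover of its skeleton with no cycle of length at most $2n_\FF+4$. Give each lifted piece the template of its image. The result is again an assembly $\Asm$, and $G(\Asm)$ covers the graph of the original assembly. Lifting the labels and the sets $\lambda(a)$ shows that $\Asm$ is valid.

As the skeleton of $\Asm$ has no parallel edges, each piece attaches its ports to distinct elements. Let $J$ be the instance formed by the facts of all pieces. After renaming, one base piece is $I_0$ itself, so $I_0\subseteq J$. We show that $J$ is a countermodel.

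\begin{lemma}[Constraints]
The instance $J$ satisfies $\varphi$ and $\Phi$.
\end{lemma}

\begin{proof}
We claim that two distinct fact nodes of $G(\Asm)$ that have the same relation and agree on two positions come from the same base piece. If they come from the same piece, this is clear, since a fact piece has one fact. Suppose that they come from different pieces. If the two positions hold different elements, the skeleton has a cycle of length $4$. If they hold the same element, then neither piece is a fact piece, so two base pieces share an element. Both cases are excluded.

As $I_0$ satisfies $\Phi$ and all determinants have size at least two,  $J$ satisfies $\Phi$. The claim also shows that distinct fact nodes of arity at least two give distinct facts. The same is true in arity one: by Proposition~\ref{prp:cert}, $\varphi$ holds at all elements of $G(\Asm)$, and it includes $[R^1]_2\bot$ for every unary $R$. So $G(J)$ is $G(\Asm)$ without its isolated elements, and $J$ satisfies $\varphi$.
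\end{proof}

\begin{lemma}[Queries]
Let $S\subseteq J$ be connected, with between $1$ and $n_\FF$ facts, and let $a\in\dom(S)$. Then the pattern $S$ with root $a$ belongs to $\lambda(a)$.
\end{lemma}

\begin{proof}
We use induction on $|S|$. Choose a fact of $S$ that contains $a$. Let $Y$ be its piece and $T$ the template of $Y$. Remove the facts of $Y$ from $S$, and let $S_1,\dots,S_j$ be the connected components of what remains.

As $S$ is connected, each $S_i$ shares some element $b_i$ with $Y$. It shares only one. Otherwise, $S_i$ would give a path in the skeleton, of length at most $2n_\FF$, that joins two elements of $Y$ and avoids $Y$; with $Y$, it would form a cycle of length at most $2n_\FF+2$.

By the induction hypothesis, $S_i$ with root $b_i$ belongs to $\lambda(b_i)$. So $S$ with root $a$ matches in $T^\lambda$ at the port attached to $a$. We conclude by condition (2) of Definition~\ref{def:valid}.
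\end{proof}

If a CQ of $\FF$ held in $J$, its image would be such a set $S$, contradicting condition (3). This proves Proposition~\ref{prp:asm}.

\section{Encoding Assemblies as Ordered Systems}\label{sec:together}

We now define an ordered system $\Sys$ with one sort, which does not depend on $I_0$, and a set of \emph{base rules}, which does. We show:

\begin{proposition}\label{prp:enc}
There is a countermodel iff some base rule $b$ is live in $\Sys\cup\{b\}$.
\end{proposition}

An element may occur in unboundedly many facts, while a rule is finite. So we represent an element by a token that visits its facts one after the other. The token carries a clock that must increase at each visit. This prevents a balance from containing a closed tour of visits that belongs to no element.

\subsection{The System}

A \emph{tally} gives a number in $\{0,\dots,n\}$ to each subformula $\dia{\rho}_n\psi$ or $[\rho]_n\psi$ of $\varphi$. It counts, up to $n$, the $\rho$-edges seen so far at an element that give safe moves (for $\dia{\rho}_n\psi$) or unsafe moves (for $[\rho]_n\psi$). The contribution of an edge depends only on its position and on the labels of its two ends. Correctness at an element depends only on its label and on the tally of all its edges.

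A \emph{state} consists of a label, a set of patterns, a tally and a \emph{clock} value in $\QQ$. We see it as a token. Its atoms are the values taken by the ranks and the clock. Its place records the type, the set of patterns, the tally, and which of these atoms each rank and the clock is equal to. The dimension is thus at most $|\varphi|^2+1$.

We describe the rules through their firings. The registers of a firing are all the rationals chosen in it.
\begin{description}
\item[Open.] Produce a state with tally zero.
\item[Close.] Consume a state whose label and tally make an element correct, whose type contains $\varphi$, and in whose patterns no CQ of $\FF$ holds.
\item[Fact.] Choose a relation $R$, a label for a fact node, and states $z_1,\dots,z_{|R|}$. Require that the fact node is correct when its neighbors have the labels of these states, and that their sets of patterns are closed on the template of $R$. For each $p$, consume $z_p$ and produce a state $z_p'$. The state $z'_p$ has the same label and patterns as $z_p$, its tally also counts the edge $R^p$ to the fact node, and its clock is strictly larger.
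\item[Base.] Choose labels for all nodes of $G(I_0)$, and a set of patterns and a clock value for each element. Require that the fact nodes are correct, and that the sets of patterns are closed on $I_0$. For each element, produce the state with its label, patterns and clock, and with the tally of its edges in $G(I_0)$.
\end{description}
The effect of a firing is the sum of the states produced minus the sum of the states consumed. All requirements only compare the chosen rationals. So the firings fall into finitely many orbits, and we keep one rule for each. The system $\Sys$ consists of the open, close and fact rules.

\begin{proof}[Proof of Proposition~\ref{prp:enc}]
Given a countermodel, take a valid assembly with one base piece, by Proposition~\ref{prp:asm}. For each element, list the ports of fact pieces that are attached to it. Give the element an initial state with clock $0$. This state is produced by the base firing if the element is in the base piece, and by an open firing otherwise. The $j$-th port in the list takes the state from clock $j-1$ to clock $j$, and a close firing consumes the last state. Each fact piece thus gives one fact firing. By validity, all these firings meet their requirements. Their effects sum to zero, so the base rule is live.

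Conversely, take a balance that uses a base rule $b$. Scale the weights to integers, and repeat each firing according to its weight. Each state is then produced as many times as it is consumed, so we can match its productions bijectively with its consumptions. In each fact firing, also link the consumption of $z_p$ to the production of $z'_p$.

These links split the productions and consumptions into paths and cycles. There is no cycle, because the clock increases at each fact firing. So we only have paths, each starting at an open or base firing and ending at a close firing. The label and the set of patterns are constant along a path.

Create one element for each path, one fact piece for each fact firing, and one base piece for each base firing. Attach each port to the path that goes through it. A path meets a base firing only at its start, so this is an assembly. The tally at the end of a path counts exactly the edges of the element in $G(\Asm)$. Hence, the requirements of the firings are the conditions of Definition~\ref{def:valid}. The assembly is valid, and Proposition~\ref{prp:asm} gives a countermodel.
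\end{proof}

\subsection{Complexity}

\begin{proof}[Proof of the upper bounds of Theorem~\ref{thm:main}]
Let $N$ be the size of the input. There are $2^{\mathrm{poly}(N)}$ types and tallies, also with numbers in binary, and $2^{|\PP|}$ sets of patterns. A firing involves polynomially many of these, and polynomially many rationals, which can be ordered in $2^{\mathrm{poly}(N)}$ ways. So we can construct $\Sys$ and all base rules in time $2^{\mathrm{poly}(N)(1+|\PP|)}$. The dimension is polynomial in $N$. By Theorem~\ref{thm:lp}, we can test the condition of Proposition~\ref{prp:enc} for every base rule within a time bound of the same form.

For finite consistency, $\PP$ is empty and this bound is exponential. In general, $|\PP|\le2^{\mathrm{poly}(N)}$ and the bound is doubly exponential.

For data complexity, $\Sys$, $\PP$ and the dimension are fixed. A base rule has size polynomial in $I_0$, and its requirements can be checked in polynomial time. We guess one, and test in polynomial time whether it is live, by Theorem~\ref{thm:lp}. So the existence of a countermodel is in NP, and FQA is in coNP.
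\end{proof}

\section{Conclusion}

We have shown that number restrictions and fixpoints can be combined in finite open-world reasoning, on relations of any arity, and we have determined the complexity. The counting test plays the role that the cycle rule plays for UIDs and FDs. The scans add the arguments that consider an element of extremal rank, and Proposition~\ref{prp:complete} shows that these two kinds of argument, suitably nested, are enough.

Two questions remain. First, our undecidability proof for arbitrary FDs counts the facts of the relation that carries them. We do not know whether FQA is decidable with fixpoints and arbitrary FDs when the FDs are the only number restrictions; this would fully extend~\cite{AB}. Second, the completeness proof goes through compactness, so it gives no explicit bound on the size of the smallest countermodel.

\end{document}
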